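\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[The sharp codimension for full flexibility]
{Flexibility of the isometric immersion system and the sharp codimension for full flexibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

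\begin{abstract}
Let $g$ be a $\C^{r,\beta}$ metric on a $d$-dimensional domain. We prove that strictly short immersions into $\R^{d+k}$ are uniform limits of $\C^{1,\alpha}$ isometric immersions whenever $\alpha\le\frac{r+\beta}{2}$ and $\alpha<\alpha_0$, where $\alpha_0=\frac{k}{2d-k}$ for $k<d$ and $\alpha_0=1$ for $k\ge d$. The value $\alpha_0=1$ was previously known only from codimension $\frac{d(d-1)}{2}+1$ on. We also prove that the codimension $d$ cannot be lowered: if $k<d$ and $\alpha$ is close to $1$, then every $\C^{1,\alpha}$ isometric immersion of a flat ball is affine on a long segment. Hence flexibility holds for all $\alpha<1$ if and only if $k\ge d$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the H\"older regularity up to which the system of {\em isometric immersions}:
\begin{equation}\label{II}
(\nabla u)^T\nabla u=g\quad\mbox{in }\;\omega\subset\R^d,\qquad u:\omega\to\R^{d+k},
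\end{equation}
is {\em flexible}, meaning that its solutions approximate uniformly every immersion with $(\nabla u)^T\nabla u<g$. Such immersions are called {\em strictly short}. By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, flexibility holds in $\C^1$ for every codimension $k\ge1$. One speaks of {\em full flexibility} when, for every $g\in\C^2$, it holds in $\C^{1,\alpha}$ for all $\alpha<1$.

Write $d_*=\frac{d(d+1)}{2}$. Lewicka and Li \cite{LL} proved flexibility for $\alpha<\frac{1}{1+2d_*/k}$ in all dimensions and codimensions. Better exponents were known at the two ends of the range of $k$. Inauen \cite{In} reached $\frac1{2d-1}$ for $k=1$, and full flexibility was obtained for $k\ge d_*-d+1$ in \cite{Lew,CHIL,IL}. How to interpolate between these two results was posed as an open problem in \cite{LL}.

\begin{table}[ht]
\centering
\begin{tabular}{||c|c||c||}
\hline
codimension & exponent $\alpha_0$ & reference\\ \hline
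$1$ & $1/(1+2d_*)$ & \cite{CDS}\\ \hline
$1$ & $1/(2d-1)$ & \cite{CHI} for $d=2$, \cite{In}\\ \hline
$d$ & $1/(d+2)$, then $1/(d+1)$ & \cite{CS}, \cite{Zhao}\\ \hline
$k\ge 1$ & $1/(1+2d_*/k)$ & \cite{LL}\\ \hline
$d_*-d+1$ & $1$ & \cite{Lew} for $d=2$, \cite{CHIL,IL}\\ \hline
$k<d$ & $k/(2d-k)$ & Theorem \ref{th_flex}\\ \hline
$k\ge d$ & $1$ & Theorem \ref{th_flex}\\ \hline
\end{tabular}
\vspace{2mm}
\caption{Flexibility of (\ref{II}) for $\alpha<\alpha_0$, when $g\in\C^2$.}
\vspace{-5mm}
\end{table}

We show that $d_*$ can be replaced by $\max\{d-k,0\}$ in the exponent of \cite{LL}. The domains we allow are the bounded open sets whose closure has arbitrarily small contractible open neighbourhoods, for instance convex sets and sets with $\bar\omega$ diffeomorphic to $\bar B_1$.

\begin{theorem}\label{th_flex}
Let $\omega\subset\R^d$ be as above and let $g\in\C^{r,\beta}(\bar\omega,\R^{d\times d}_{\sym,>})$, where $r+\beta>0$. Assume that:
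\begin{equation}\label{range}
0<\alpha\le\frac{r+\beta}{2}\quad\mbox{and}\quad
\alpha<\alpha_0\doteq\begin{cases}\frac{k}{2d-k}&\mbox{if }1\le k<d,\\ 1&\mbox{if }k\ge d.\end{cases}
\end{equation}
Then for every immersion $u\in\C^1(\bar\omega,\R^{d+k})$ with $(\nabla u)^T\nabla u<g$ in $\bar\omega$, and every $\epsilon>0$, there is $\bar u\in\C^{1,\alpha}(\bar\omega,\R^{d+k})$ such that:
$$\|\bar u-u\|_0\le\epsilon\quad\mbox{and}\quad(\nabla\bar u)^T\nabla\bar u=g\quad\mbox{in }\;\bar\omega.$$
\end{theorem}

The exponent $\alpha_0$ exceeds that of \cite{LL} for all $d$ and $k$. It equals the exponent of \cite{In} at $k=1$, and it improves on all the results in the table for $2\le k\le d_*-d$. The endpoint $\alpha=\frac{r+\beta}{2}$ is included whenever it lies below $\alpha_0$. Our second main result shows that the condition $k\ge d$ is necessary for full flexibility.

\begin{theorem}\label{th_rigid}
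For every $d\ge2$ there is $\alpha_1=\alpha_1(d)<1$ with the following property. Let $1\le k<d$ and $\alpha>\alpha_1$, and let $u\in\C^{1,\alpha}(\bar\omega,\R^{d+k})$ satisfy $(\nabla u)^T\nabla u=\Id_d$. Then each closed ball of radius $R$ in $\omega$ contains a segment of length $R$ on which $u$ is affine.
\end{theorem}

In particular, such maps cannot approximate the strictly short immersion $x\mapsto(x/4,0)$. Together, the two theorems give:

\begin{corollary}
The system (\ref{II}) is fully flexible if and only if $k\ge d$.
\end{corollary}

For $k<d$ we do not determine the exact threshold. We only show that it lies between $\frac{k}{2d-k}$ and $\alpha_1(d)<1$. The value for $d=2$, $k=1$ is a well-known open problem.

Theorem \ref{th_flex} also applies to thin prestrained films $\omega\times B_h\subset\R^d\times\R^k$. The argument of \cite[Section 4]{LL} converts a $\C^{1,\alpha}$ isometric immersion of the midplate into the bound $\inf\mathcal E^h_g\le Ch^{4\alpha/(1+\alpha)}$ on the non-Euclidean energy defined there. For a $\C^2$ prestrain, (\ref{range}) therefore gives $\inf\mathcal E_g^h\le Ch^\theta$ for all $\theta<2\min\{k/d,1\}$.

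\subsection{The main technical contribution}
Theorem \ref{th_flex} follows by iterating a {\em stage} for the von K\'arm\'an system with a linear term. Given symmetric matrix fields $b=(b^1,\ldots,b^k)$, which play the role of the second fundamental form, we set:
$$\Q(v)\doteq(\nabla v)^T\nabla v-2\langle v,b\rangle\qquad\mbox{for }\;v:\R^d\to\R^k.$$

\begin{theorem}\label{th_stage}\textup{[STAGE]}
Let $1\le k\le d$, $\delta\in(0,1)$ and $\bar C\ge1$. There are arbitrarily small $\tau>0$, each with a matrix $S\in\R^{d\times d}_\sym$ and a constant $C_\tau$, such that the following holds for $P=\mathrm{diag}(\tau\,\Id_k,\tau^2\,\Id_{d-k})$. For all symmetric matrix fields $A,b^1,\ldots,b^k$ on $\R^d$ with $\|A\|_2+\|b\|_2\le\bar C$, there exist smooth $v:\R^d\to\R^k$ and $w:\R^d\to\R^d$ satisfying:
\begin{align*}
&\|v\|_2+\|w\|_2\le C_\tau,\qquad\|P(\nabla^2v)P\|_0\le\tau^{2-\delta},\\
&\big\|P\big(A+S-\Q(v)-2\,\sym\nabla w\big)P\big\|_0\le\tau^{4-2\delta}.
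\end{align*}
\end{theorem}

For $k=d$, this reduces the defect by almost $\tau^2$ while the Hessian grows only by $\tau^{-\delta}$. There are three ingredients.
\begin{itemize}
\item[(i)] Modulo symmetric gradients, a rank-one defect can be moved into thin parallel slabs, with an error of second order in their spacing. Slabs in general position in $\R^k$ meet at most $k$ at a time, however many directions are used. This is why $k$ normal directions suffice.
\item[(ii)] Each corrugation is supported on a finite Cantor-like family of slabs, and its second derivative lives, to leading order, on a still finer one. The regions where its normal direction turns have the same structure. Later corrugations thus meet at most $k-1$ earlier obstacles at a time.
\item[(iii)] The remaining, milder part of the Hessian is removed by flattening $v$ in the direction that is about to be corrugated.
\end{itemize}
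When $k<d$, the last $d-k$ variables act as parameters. Rotating their choice through $d$ consecutive stages contracts all lengths by $\tau^{2d-k}$ and heights by almost $\tau^{2d}$. This gives $1+\alpha_0=\frac{2d}{2d-k}$.

\subsection{Comparison with the literature}
The iteration by mollification and commutator estimates comes from Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. K\"all\'en \cite{Kallen} first reached all $\alpha<\min\{\frac{r+\beta}2,1\}$, in large codimension; see also \cite{Mar} for codimension $d_*$. The removal of oscillatory errors by integration by parts is due to Cao, Hirsch and Inauen \cite{CHI}, and was developed in \cite{In,Lew,CHIL}. The form of $\Q$ and the passage from a von K\'arm\'an stage to (\ref{II}) follow Inauen and Lewicka \cite{IL}. We prove this passage anew, since our stage is anisotropic. Separating building blocks by their supports recalls the Mikado flows of \cite{DS}, and the coverings in Appendix \ref{appB} are of the type used in dimension theory \cite{Os}.

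For smooth immersions, the obstruction in Theorem \ref{th_rigid} goes back to Chern and Kuiper \cite{CK}; see \cite{VWKG} for the confinement of flat balls. Its algebraic core is the lemma on flat bilinear forms \cite{Moore}. In H\"older classes, rigidity is known for $d=2$, $k=1$ and $\alpha>\frac23$, by work of Borisov; see \cite{CDS}, and \cite{DP} for flat metrics. Our proof rests on a dimension estimate for currents whose values stay away from simple vectors. For measures, estimates of this kind are found in \cite{ADHR}, and the use of heat flow monotonicity for such questions is due to Stolyarov \cite{St}.

\subsection{Organization of the paper}
Section \ref{sec_prep} states three lemmas, two of which are proved in the appendices. Section \ref{sec_stage} contains the stage construction and section \ref{sec_NK} the proof of Theorem \ref{th_flex}. Section \ref{sec_rigid}, which is independent of the others, proves Theorem \ref{th_rigid}.

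\subsection{Notation}
Functions in $\C^{r,\beta}(\bar\omega)$ are restrictions of functions in $\C^{r,\beta}(\R^d)$, and $\|\cdot\|_m$ is the $\C^m$ norm. Positive definite symmetric matrices form the set $\R^{d\times d}_{\sym,>}$. We write $\xi\odot\zeta=\sym(\xi\otimes\zeta)$. A number is {\em dyadic} if it equals $2^{-j}$ for an integer $j\ge0$. Sums over the scales $\rho,\sigma$ run over dyadic values.

\section{The preparatory statements}\label{sec_prep}

In sections \ref{sec_prep}, \ref{sec_stage} and in the appendices, $1\le k\le d$ and $x=(y,z)\in\R^k\times\R^{d-k}$. Sets and functions on $\R^k$ are extended to $\R^d$ independently of $z$. Fields on $\R^d$ are smooth, with bounded derivatives of every order. We write $E\equiv E'$ if $E-E'=\sym\nabla w$ for such a field $w$.

For a covariant tensor field $E$, let $|E|_\rho$ be the supremum of its norm in the coordinates $(y,z/\rho)$. Thus every $z$-index, including those of derivatives, carries a factor $\rho$. We have $|E|_{\rho'}\le|E|_\rho$ for $\rho'\le\rho$, and the two are comparable when $\rho/\rho'$ is bounded. If $k=d$, these are all the sup norm. For a symmetric matrix field $E$, define its linearized curvature and its size at scale $\rho$:
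$$\mathfrak C(E)_{ij,pq}=\partial_{ip}E_{jq}+\partial_{jq}E_{ip}-\partial_{iq}E_{jp}-\partial_{jp}E_{iq},\qquad
[E]_\rho=\rho^{-2}|E|_\rho+|\mathfrak C(E)|_\rho.$$
One checks that $\mathfrak C(\sym\nabla w)=0$ and that, for scalar functions $f,\bar f$:
\begin{equation}\label{gauss}
\mathfrak C(f\nabla^2\bar f)_{ij,pq}=-\mathfrak C(\nabla f\odot\nabla\bar f)_{ij,pq}
=\partial_{ip}f\partial_{jq}\bar f+\partial_{jq}f\partial_{ip}\bar f-\partial_{iq}f\partial_{jp}\bar f-\partial_{jp}f\partial_{iq}\bar f.
\end{equation}
If a vector field $\mathsf v(t,x)$ and a function $\mathsf q(t,x)$ are evaluated at $t=\langle\zeta,x\rangle$, the chain rule gives the integration by parts formulas:
\begin{equation}\label{ibp}
\zeta\odot\partial_t\mathsf v\equiv-\sym\nabla_x\mathsf v,\qquad\partial_t^2\mathsf q\;\zeta\otimes\zeta\equiv\nabla_x^2\mathsf q.
\end{equation}

The first lemma turns a bound on curvature into bounds on derivatives.

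\begin{lemma}\label{lem_reg}
For dyadic $\rho'<\rho$ we have $E\equiv\sum_{\rho'<\sigma\le\rho}E^\sigma+E'$, where:
$$|\nabla^mE^\sigma|_\sigma\le C\sigma^{2-m}[E]_\rho\quad\mbox{for }\;m\le4,\qquad[E']_{\rho'}\le C[E]_\rho,\qquad C=C(d).$$
\end{lemma}

\begin{proof}
Fix an even $\hat\varphi\in\C_c^\infty(B_2)$ equal to $1$ on $B_1$, and let $\Pi_\sigma$ be the Fourier multiplier $\hat\varphi(\sigma\xi_y,\sigma^2\xi_z)$. Then $\Pi_{\sigma/2}\Pi_\sigma=\Pi_\sigma$. In the coordinates $(y,z/\sigma)$, the operator $\Delta^{-1}(1-\Pi_\sigma)$ is convolution with a kernel of $L^1$ norm $C\sigma^2$. In the same coordinates:
$$\Delta E=\Big[\sum_i\mathfrak C(E)_{ij,iq}\Big]_{j,q}+\sym\nabla(2\dv E-\nabla\tr E).$$
Hence $(1-\Pi_\sigma)E\equiv E'_\sigma$ with $|E'_\sigma|_\sigma\le C\sigma^2|\mathfrak C(E)|_\sigma$. Since $\mathfrak C(E'_\sigma)=(1-\Pi_\sigma)\mathfrak C(E)$, we get $[E'_\sigma]_\sigma\le C[E]_\rho$ for all $\sigma\le\rho$. By telescoping:
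$$E\equiv\Pi_\rho E+\sum_{\rho'<\sigma\le\rho}\Pi_{\sigma/2}E'_\sigma+E'_{\rho'}.$$
Take $E'=E'_{\rho'}$ and $E^\sigma=\Pi_{\sigma/2}E'_\sigma$, and add $\Pi_\rho E$ to $E^\rho$.
\end{proof}

A {\em schedule} consists of steps $i=1\ldots I$, directions $\zeta_i\in\Z^k\setminus\{0\}$, and a partition of the steps into {\em blocks} of consecutive ones. We denote by $e(i)$ the last step in the block of $i$. The steps receive dyadic scales $l_i$ with $l_i/l_{i+1}\ge L_0$, where $L_0$ is a large power of $2$. Given a width $c_0\in(0,\frac14)$ and offsets $t_i\in\R$, we set:
$$W^j(t_i)=\{t\in\R;\ \dist(t/l_j-t_i,\Z)\le c_0\},\qquad\W_i^j=\{y\in\R^k;\ \langle\zeta_i,y\rangle\in W^j(t_i)\}.$$
We call $\W_i^j$ the {\em wall} of step $i$ at the scale of step $j$. If $L_0\ge4/c_0$, each component of $W^j(t_i)$ contains at least $c_0l_j/l_{j+1}$ components of $W^{j+1}(t_i)$. Consequently, for any offset and any $j\le j'$:
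\begin{equation}\label{count}
W^j\cap\ldots\cap W^{j'}\ \mbox{ contains at least $c_0^I\,l_j/l_{j'}$ components of $W^{j'}$ per period $l_j$.}
\end{equation}

In the next two lemmas $c_0$, $t_i$, $L_0$ and $C$ depend only on $d$ and the schedule, and not on the scales. The first one provides the normal directions.

\begin{lemma}\label{lem_normal}
The numbers $c_0,t_i,L_0$ can be chosen so that each step $i$ has a locally finite family $\mathcal U_i$ of open convex {\em patches} $U\subset\R^k$, with unit vectors $m_U\in\R^k$ and cutoffs $\varphi_U,\chi_U\in\C_c^\infty(U,[0,1])$, having the following properties. Put $\Phi_i=\sum_{U\in\mathcal U_i}\varphi_Um_U$.
\begin{itemize}
\item[(i)] Each $U\in\mathcal U_i$ has diameter at most $Cl_i$ and contains a ball of radius $l_i/C$. We have $\chi_U=1$ near $\supp\varphi_U$, and for $m=1,2,3$:
$$|\nabla^m\chi_U|\le Cl_i^{-m},\qquad|\nabla^m\varphi_U|\le Cl_i^{-1}l_{e(i)}^{1-m}.$$
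\item[(ii)] A point lies in at most $k$ patches of $\mathcal U_i$, and the Gram matrix of their vectors $m_U$ is at least $C^{-1}\Id$. Moreover, $|\Phi_i|\ge C^{-1}$ on $\W_i^i$.
\item[(iii)] Let $i<j$ and let $U\in\mathcal U_j$ meet $\W_i^j$. Then $\langle\Phi_i,m_U\rangle$ vanishes at some point of $U$. If $j\le e(i)$, it vanishes on all of $U$.
\end{itemize}
\end{lemma}

The second one is the {\em step} of the construction. We regard $\zeta_i$ and $B$ below as vectors of $\R^k\times\{0\}$ and $\{0\}\times\R^{d-k}$, and we enlarge $L_0$ if necessary.

\begin{lemma}\label{lem_step}\textup{[STEP]}
Fix a step $i$ and write $\zeta=\zeta_i$, $l=l_i$, $\ell=l_{e(i)}$. Let $R\ge l$ and $\kappa>0$. Suppose that the function $F$ and each component $B_c$ of $B:\R^d\to\R^{d-k}$ satisfy:
\begin{equation}\label{FB}
\begin{split}
&|F|\le\kappa R^2,\qquad|\nabla F|_l\le\kappa R,\qquad|\nabla^mF|_l\le\kappa l^{2-m}\quad(2\le m\le4),\\
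&|B_c|\le\kappa R,\qquad|\nabla^mB_c|_l\le\kappa l^{1-m}\quad(1\le m\le4).
\end{split}
\end{equation}
Then there are a constant matrix $S'$, independent of $F$ and $B$, and a function $f$ such that:
\begin{itemize}
\item[(i)] $\supp f\subset\W_i^j$ for $i\le j\le e(i)$, and $|\nabla^mf|_\ell\le C\kappa^{1/2}R\,\ell^{1-m}$ for $m=0,1,2$.
\item[(ii)] For each $j>e(i)$, we have $|\nabla^2f|_\ell\le C\kappa^{1/2}R/l$ on the complement of $\W_i^j$.
\item[(iii)] There are fields with $[E_\sigma]_\sigma\le C\kappa$ and $[E']_\ell\le C\kappa R^2/l^2$ for which:
$$\nabla f\otimes\nabla f\equiv F\,\zeta\otimes\zeta+2\,\zeta\odot B+S'+\sum_{\ell\le\sigma\le l}E_\sigma+E'.$$
\end{itemize}
\end{lemma}

\section{The stage construction and a proof of Theorem \ref{th_stage}}\label{sec_stage}

\step{1. (The parameters)} Fix an integer $s>3/\delta$. The schedule has $s^2$ {\em rounds}. Each round has $k_*=k(k+1)/2$ steps, whose directions are the vectors $e_p$ and $e_p+e_q$, $p<q$, of $\R^k$. A block consists of $s$ consecutive rounds. Let $L\ge L_0^{k_*}$ be a large power of $2$ and set:
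$$R_n=L^{-n},\qquad\tau=R_{s^2},\qquad\kappa_n=L^{2s+2\lfloor(n-1)/s\rfloor}.$$
The steps of round $n$ have the scales $R_n,R_n/L_0,\ldots,R_n/L_0^{k_*-1}$. For dyadic $\rho$ put $\kappa(\rho)=\kappa_n$ if $R_n<\rho\le R_{n-1}$ with $n\le s^2$, and $\kappa(\rho)=\kappa_{s^2+1}=L^{4s}$ if $\rho\le\tau$.

We write $X\lesssim Y$ for $X\le C(\log L)^CY$, where $C$ depends only on $d,s,\bar C$. The number of dyadic scales in $[l_I,1]$ is $\lesssim1$. For a step $j$ of round $n$, abbreviate:
$$\kappa=\kappa_n,\qquad R=R_{n-1},\qquad l=l_j,\qquad\ell=l_{e(j)}.$$
Then we have:
\begin{equation}\label{param}
R/l\lesssim L,\qquad R/\ell\lesssim L^s\le\kappa^{1/2},\qquad\kappa(l)\ge\kappa,\qquad\kappa(\ell)\ge L^2\kappa,
\end{equation}
and the value of $\kappa$ at any step of a later block is at least $L^2\kappa$. An {\em error of order $\rho_0$} is a sum $\sum_{l_I\le\rho\le\rho_0}E_\rho$ with $[E_\rho]_\rho\lesssim\kappa(\rho)$.

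We first replace $A,b$ by their mollifications at scale $\tau^6$. This keeps the $\C^2$ bound and changes the fields by at most $C\tau^6$. All their derivatives are now bounded in terms of $L$ and $\bar C$. The same will hold for every field constructed below, including the fields $w$ implicit in $\equiv$. Indeed, we perform a fixed number of operations of the following kinds: differentiation, convolution with integrable kernels, multiplication, taking square roots of functions with a fixed positive lower bound, and interpolation on patches. This gives the constant $C_\tau$.

\step{2. (Setting up the induction)} We start from $v=0$, $S=0$. Step $j$ adds to $v$ a field $\psi_j+f_j\nu_j$ and adds a constant matrix to $S$. Here $f_j$ comes from Lemma \ref{lem_step}, applied with a parameter $\lesssim\kappa$, and $\nu_j=\Phi_j/|\Phi_j|$. By Lemma \ref{lem_normal}, $\nu_j$ is defined near $\W_j^j\supset\supp f_j$, and on this wall:
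\begin{equation}\label{nu}
|\nabla^m\nu_j|\le Cl^{-1}\ell^{1-m}\quad\mbox{for }\;m=1,2,3.
\end{equation}
We shall prove inductively that:
\begin{align}
&|\nabla^m\psi_j|_l\lesssim\kappa^{1/2}l^{2-m}\quad\mbox{for }\;m=0,1,2,\label{ind1}\\
&\mbox{after round $n$,}\quad A+S-\Q(v)\equiv\mbox{an error of order }R_n.\label{ind2}
\end{align}
For $n=0$, (\ref{ind2}) holds because $[A]_1\le C$. We will use the identity, valid for any $\phi:\R^d\to\R^k$:
\begin{equation}\label{incr}
\Q(v+\phi)-\Q(v)\equiv(\nabla\phi)^T\nabla\phi-2\langle\phi,\nabla^2v\rangle-2\langle\phi,b\rangle.
\end{equation}

\step{3. (The defect decomposition)} Assume (\ref{ind2}) after round $n-1$. Apply Lemma \ref{lem_reg} with $\rho'=R_n$ to each term $E_\rho$ with $\rho>R_n$. Up to an error of order $R_n$, we get:
$$A+S-\Q(v)\equiv D=\sum_{R_n<\sigma\le R}D^\sigma,\qquad|\nabla^mD^\sigma|_\sigma\lesssim\kappa\sigma^{2-m}\quad(m\le4).$$
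Let $D_{zz}$ be the lower right $(d-k)\times(d-k)$ block. Since $|D^\sigma_{zz}|_{R_n}=(R_n/\sigma)^2|D^\sigma_{zz}|_\sigma$, we have $[D_{zz}]_{R_n}\lesssim\kappa$. So $D_{zz}$ is an error of order $R_n$. The matrices $\zeta\otimes\zeta$ of one round form a basis of $\R^{k\times k}_\sym$, and therefore:
$$D-D_{zz}=\sum_\zeta\big(F_\zeta\,\zeta\otimes\zeta+2\,\zeta\odot B_\zeta\big),$$
where $F_\zeta$ is linear in the block $D_{yy}$, the vectors $B_{e_p}$ are the rows of $D_{yz}$, and the other $B_\zeta$ vanish. The contribution of $D^\sigma$ to $|\nabla^mF_\zeta|_l$ is $\lesssim\kappa\sigma^{2-m}$. Its contribution to $|\nabla^m(B_\zeta)_c|_l$ is $\lesssim\kappa\sigma^{1-m}$. Hence (\ref{FB}) holds with $\Theta\kappa$ in place of $\kappa$, for some $\Theta\lesssim1$ independent of $A$ and $b$.

For the step $j$ of this round with direction $\zeta$, let $f_j$ and $S'$ be given by Lemma \ref{lem_step} for $F_\zeta,B_\zeta$, and add $S'$ to $S$. To obtain (\ref{ind2}), it remains to find $\psi_j$ satisfying (\ref{ind1}) such that, up to an error of order $R_n$:
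\begin{equation}\label{goal}
\Q(v+\psi_j+f_j\nu_j)-\Q(v)\equiv F_\zeta\,\zeta\otimes\zeta+2\,\zeta\odot B_\zeta+S'.
\end{equation}
Here and below, $v=\sum_{i<j}(\psi_i+f_i\nu_i)$ is the field present before step $j$.

\step{4. (The Hessian in the new directions)} For $U\in\mathcal U_j$ put $v_U=\langle v,m_U\rangle$. We claim that:
\begin{equation}\label{mild}
|\nabla^2v_U|_l\lesssim\kappa^{1/2}\quad\mbox{on }\;U.
\end{equation}
The terms $\psi_i$ obey this bound by (\ref{ind1}). Suppose that $i<j$ lies in the block of $j$. Then $\langle f_i\nu_i,m_U\rangle=0$ on $U$. Indeed, either $U$ misses $\W_i^j\supset\supp f_i$, or Lemma \ref{lem_normal}\,(iii) applies.

Now let $i$ lie in an earlier block, and denote its parameters by $\kappa',R',l',\ell'$. Then $l\le\ell'$ and $(\kappa')^{1/2}R'/l'\lesssim\kappa^{1/2}$. With $\vartheta=\langle\nu_i,m_U\rangle$ we have:
$$\nabla^2(f_i\vartheta)=\vartheta\nabla^2f_i+2\nabla f_i\odot\nabla\vartheta+f_i\nabla^2\vartheta.$$
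By (\ref{nu}) and Lemma \ref{lem_step}\,(i), the last two terms are $\lesssim(\kappa')^{1/2}R'/l'$ in $|\cdot|_{\ell'}$. If $U$ misses $\W_i^j$, so is the first, by Lemma \ref{lem_step}\,(ii). If $U$ meets $\W_i^j$, then $\langle\Phi_i,m_U\rangle$ vanishes at a point of $U$. Thus $|\vartheta|\le Cl/l'\le C\ell'/l'$ on $U\cap\supp f_i$. Since $|\nabla^2f_i|_{\ell'}\lesssim(\kappa')^{1/2}R'/\ell'$, the first term obeys the same bound again. This proves (\ref{mild}).

\step{5. (Flattening)} Choose in each $U\in\mathcal U_j$ a regular $k$-simplex of side at least $l/C$. Let $\lambda_U(y,z)$ be affine in $y$ and equal to $v_U(y,z)$ when $y$ is a vertex. This interpolation commutes with $\partial_z$. Applying the usual interpolation bounds to $v_U$, $\partial_zv_U$ and $\partial_z^2v_U$, we get from (\ref{mild}), on $U$:
\begin{equation}\label{interp}
|\nabla^m(v_U-\lambda_U)|_l\lesssim\kappa^{1/2}l^{2-m}\quad(m=0,1,2),\qquad|\nabla^2\lambda_U|_\ell\lesssim\kappa^{1/2}\ell/l.
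\end{equation}
The factor $\ell/l$ appears because every nonzero entry of $\nabla^2\lambda_U$ has a $z$-index.

Let $\mathcal F\subset\mathcal U_j$ be a family of patches with a common point. On their intersection, let $\psi_{\mathcal F}$ be the vector in $\mathrm{span}\{m_U\}_{U\in\mathcal F}$ with $\langle\psi_{\mathcal F},m_U\rangle=v_U-\lambda_U$ for all $U\in\mathcal F$. Set $\psi_\emptyset=0$ and define:
$$\psi_j=-\sum_{\mathcal F}\Big(\prod_{U\in\mathcal F}\chi_U\prod_{U\in\mathcal U_j\setminus\mathcal F}(1-\chi_U)\Big)\psi_{\mathcal F}.$$
The weights sum to $1$, and where $\chi_U=1$ only families containing $U$ contribute. Hence:
\begin{equation}\label{flat}
\langle v+\psi_j,m_U\rangle=\lambda_U\quad\mbox{near }\;\supp\varphi_U.
\end{equation}
By Lemma \ref{lem_normal}\,(i), (ii) and (\ref{interp}), we can write $\psi_j=\sum_U\psi_Um_U$, where each scalar function $\psi_U$ is supported in $U$ and satisfies the bound (\ref{ind1}). This proves (\ref{ind1}). By (\ref{incr}):
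$$\Q(v+\psi_j)-\Q(v)\equiv(\nabla\psi_j)^T\nabla\psi_j-2\sum_U\psi_U\nabla^2v_U-2\langle\psi_j,b\rangle.$$
By (\ref{gauss}), (\ref{mild}) and $\|b\|_2\le\bar C$, each of the three terms has $[\,\cdot\,]_l\lesssim\kappa$. So this increment is an error of order $R_n$.

\step{6. (Adding the corrugation)} Write $f=f_j$ and $\nu=\nu_j$. From $|\nu|=1$, (\ref{incr}) and (\ref{flat}):
$$\Q(v+\psi_j+f\nu)-\Q(v+\psi_j)\equiv\nabla f\otimes\nabla f+f^2(\nabla\nu)^T\nabla\nu-2\sum_U\frac{f\varphi_U}{|\Phi_j|}\nabla^2\lambda_U-2f\langle\nu,b\rangle.$$
We estimate the last three terms by Lemma \ref{lem_step}\,(i) and (\ref{nu}). For the middle one we also use (\ref{gauss}) and (\ref{interp}):
$$\big[f^2(\nabla\nu)^T\nabla\nu\big]_\ell\lesssim\kappa\frac{R^2}{l^2},\qquad
\Big[\sum_U\frac{f\varphi_U}{|\Phi_j|}\nabla^2\lambda_U\Big]_\ell\lesssim\kappa^{1/2}\frac R\ell\cdot\kappa^{1/2}\frac\ell l,\qquad
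\big[f\langle\nu,b\rangle\big]_\ell\lesssim\kappa^{1/2}\frac R\ell.$$
By (\ref{param}) all three are $\lesssim L^2\kappa\le\kappa(\ell)$. The same holds for $[E']_\ell$ in Lemma \ref{lem_step}\,(iii), and the fields $E_\sigma$ there satisfy $[E_\sigma]_\sigma\lesssim\kappa\le\kappa(\sigma)$. This proves (\ref{goal}) and closes the induction.

\step{7. (The end of proof)} After round $s^2$ there is $w$ such that $E=A+S-\Q(v)-2\,\sym\nabla w$ is an error of order $\tau$. Since $l_I\ge\tau/C$, we obtain $|E|_\tau\lesssim L^{4s}\tau^2$. Since $\kappa_n\le L^{4s}$, the bounds (\ref{param}), (\ref{nu}), (\ref{ind1}) and Lemma \ref{lem_step}\,(i) give $\|v\|_0+|\nabla^2v|_\tau\lesssim L^{3s}$.

We have $\|PMP\|_0=\tau^2|M|_\tau$ for any matrix field $M$, and $\tau^{-\delta}=L^{\delta s^2}$ with $\delta s^2>3s$. Restoring the original $A$ and $b$ changes $E$ by at most $C\tau^6(1+\|v\|_0)\le C\tau^5$. The required estimates thus hold for all large $L$. \qed

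\section{The Nash-Kuiper iteration and a proof of Theorem \ref{th_flex}}\label{sec_NK}

\step{1. (The scales)} Let $\bar k=\min\{k,d\}$. Only $\bar k$ normal directions will be used. By (\ref{range}), the number $\theta=(1+\alpha)(2d-\bar k)/d$ is less than $2$. Choose $\delta\in(0,1)$ with $\theta<2-\delta$. Apply Theorem \ref{th_stage} with $\bar k$ in place of $k$, with the constant $\bar C=\bar C(d,k)$ found in part 3 below, and with $\tau$ so small that:
\begin{equation}\label{tau}
\tau^2+\tau^{2-\delta}\le\tfrac12\tau^\theta.
\end{equation}
Let $P^{(n)}$ be the diagonal matrix with entries $\tau$ in the positions $n+1,\ldots,n+\bar k$ modulo $d$, and $\tau^2$ elsewhere. After a cyclic permutation of the coordinates, Theorem \ref{th_stage} holds with $P^{(n)}$ and a matrix $S^{(n)}$. For small $p_0,\eta_0>0$ define:
$$P_n=p_0P^{(0)}\cdots P^{(n-1)},\qquad h_n=p_0\eta_0\tau^{n\theta},\qquad\hat P_n=P_n/p_n,\qquad\eta_n=h_n/p_n,$$
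where $p_n$ is the largest entry of $P_n$. Below, $K$ denotes constants that may depend on $\tau,\alpha,g$ and the dimensions, but not on $n$, $p_0$, $\eta_0$, or the map $u_0$ chosen in part 2. Since $P_{n+d}=\tau^{2d-\bar k}P_n$:
\begin{equation}\label{scales}
|\hat P_n^{-1}|\le K,\qquad\tau^2\le\frac{p_{n+1}}{p_n}\le\tau,\qquad\frac1K\Big(\frac{p_n}{p_0}\Big)^\alpha\le\frac{\eta_n}{\eta_0}\le K\Big(\frac{p_n}{p_0}\Big)^\alpha.
\end{equation}
The constant matrices $S^{(n)}$ are accounted for by setting:
$$g_n=g-\sum_{m\ge n}\eta_m^2\hat P_m^{-1}S^{(m)}\hat P_m^{-1}.$$
These fields do not depend on $p_0$, and $|g_n-g|\le K\eta_n^2$.

\step{2. (The initial immersion)} Choose open sets $\omega\Subset\omega'\Subset\omega''\subset\Omega$ such that $\omega''$ is contractible, $\Omega$ is bounded and smooth, and $u$ is a strictly short immersion for $g$ on $\bar\Omega$. Fix $\eta_0$ small, so that $u$ is also strictly short for $g_0$. By the Nash-Kuiper theorem \cite{Nash,Kuiper}, a strictly short immersion of $\bar\Omega$ in positive codimension is a uniform limit of $\C^1$ isometric immersions. We apply it to smooth approximations of $g_0$ and $u$, and smooth the outcome. This gives a smooth $u_0$ with:
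$$\|u_0-u\|_0\le\epsilon/2,\qquad|g_0-(\nabla u_0)^T\nabla u_0|\le\eta_0^2.$$
As $\omega''$ is contractible, $u_0$ has on it $\bar k$ smooth orthonormal normal fields. They form the columns of a matrix $N_0$. Let $\omega_n$ be the neighbourhood of $\omega'$ of radius $4\sum_{m\ge n}p_m$. We now take $p_0$ so small that $\omega_0\Subset\omega''$ and, with norms on $\omega_0$:
\begin{equation}\label{p0}
p_0(\|u_0\|_2+\|N_0\|_2)\le\eta_0,\qquad p_0^{2\alpha}\le\eta_0^3.
\end{equation}
We will construct smooth maps $u_n$ on $\omega_n$ such that:
\begin{equation}\label{Hn}
|P_n(\nabla^2u_n)P_n|\le h_n,\qquad\big|P_n\big(g_n-(\nabla u_n)^T\nabla u_n\big)P_n\big|\le h_n^2,\qquad\|u_{n+1}-u_n\|_1\le K\eta_n.
\end{equation}
The first two bounds hold for $n=0$.

\step{3. (The inductive step)} Write $\eta=\eta_n$, $P=P^{(n)}$, $S=S^{(n)}$, and rescale:
$$U(\xi)=u_n(P_n\xi)/p_n,\qquad G(\xi)=\hat P_n\,g_n(P_n\xi)\,\hat P_n.$$
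Then $|\nabla^2U|\le\eta$ and $|G-(\nabla U)^T\nabla U|\le\eta^2$ on the $4$-neighbourhood of $O=P_n^{-1}\omega_{n+1}$. Let $\bar U,\bar G$ be the convolutions of $U,G$ with a fixed even mollifier supported in $B_1$. We use the commutator estimate of \cite[Lemma 2.1]{CDS}: for a mollifier $\phi_l$ at scale $l$ and $a\in(0,1]$,
\begin{equation}\label{comm}
\big\|\nabla^m\big((f\bar f)*\phi_l-(f*\phi_l)(\bar f*\phi_l)\big)\big\|_0\le C_ml^{2a-m}[f]_{\C^{0,a}}[\bar f]_{\C^{0,a}}.
\end{equation}
Together with the standard bounds, it gives on the $3$-neighbourhood of $O$:
$$\|\bar U-U\|_1+\|\nabla^2\bar U\|_2\le C\eta,\qquad\|A\|_2\le C\quad\mbox{for }\;A=\eta^{-2}\big(\bar G-(\nabla\bar U)^T\nabla\bar U\big),$$
where $C=C(d,k)$. Moreover, by (\ref{range}), (\ref{scales}) and (\ref{p0}):
\begin{equation}\label{Gbar}
|G-\bar G|\le Kp_n^{2\alpha}\le K\eta_0\eta^2.
\end{equation}

The matrix $\nabla\bar U\hat P_n^{-1}$ is within $K\eta_0$ of $\nabla u_0(P_n\xi)$. For small $\eta_0$ we may thus project the columns of $N_0(P_n\xi)$ onto the normal space of $\bar U$ and orthonormalize them. Call the result $N$, and let $T=\nabla\bar U((\nabla\bar U)^T\nabla\bar U)^{-1}$. Both are smooth functions of $\nabla\bar U$ and $N_0(P_n\xi)$, on a compact set determined by $g$ and $\tau$. By (\ref{scales}) and (\ref{p0}), $p_n\|N_0\|_2\le K\eta$. Hence:
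$$|T|\le K,\qquad\|\nabla N\|_1+\|\nabla T\|_1\le K\eta.$$
For the columns $N^q$ of $N$, put $b^q=\eta^{-1}\langle\nabla^2\bar U,N^q\rangle$. Then $\|b\|_2\le C(1+K\eta_0)\le2C$. We multiply $A$ and $b$ by a cutoff that equals $1$ on $O$, is supported in the closed $2$-neighbourhood of $O$, and has bounded $\C^2$ norm. The resulting fields on $\R^d$ satisfy $\|A\|_2+\|b\|_2\le\bar C(d,k)$.

Let $v,w$ be given by Theorem \ref{th_stage}, and define:
$$\tilde U=\bar U+\eta Nv+\eta^2Tw\quad\mbox{on }\;O,\qquad u_{n+1}(x)=p_n\tilde U(P_n^{-1}x).$$
We have $(\nabla\bar U)^TN=0$, $(\nabla\bar U)^TT=\Id_d$ and $(\nabla\bar U)^T\nabla N^q=-\eta b^q$. Therefore:
\begin{align*}
&\big|(\nabla\tilde U)^T\nabla\tilde U-(\nabla\bar U)^T\nabla\bar U-\eta^2\big(\Q(v)+2\,\sym\nabla w\big)\big|\le K\eta^3,\\
&|\nabla^2\tilde U-\nabla^2\bar U-\eta N\nabla^2v|\le K\eta^2,\qquad\|\tilde U-U\|_1\le K\eta.
\end{align*}
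By Theorem \ref{th_stage}, (\ref{tau}) and (\ref{Gbar}), if $\eta_0$ is small enough:
\begin{align*}
&|P(\nabla^2\tilde U)P|\le\eta(\tau^2+\tau^{2-\delta}+K\eta_0)\le\eta\tau^\theta,\\
&\big|P\big(G+\eta^2S-(\nabla\tilde U)^T\nabla\tilde U\big)P\big|\le\eta^2(\tau^{4-2\delta}+K\eta_0)\le\eta^2\tau^{2\theta}.
\end{align*}
Scaling back, we obtain the first two bounds of (\ref{Hn}) at $n+1$ and the third one at $n$.

\step{4. (Convergence)} By (\ref{scales}) and (\ref{Hn}), the maps $u_n$ converge in $\C^1(\omega')$ to an isometric immersion $\bar u$ of $g$. For small $\eta_0$ we have $\|\bar u-u_0\|_0\le K\eta_0\le\epsilon/2$. The difference $u_{n+1}-u_n$ has its Hessian bounded by $K\eta_n/p_n$ on the $p_{n+1}$-neighbourhood of $\omega'$. Thus for $x,x'\in\omega'$:
$$|\nabla(\bar u-u_0)(x)-\nabla(\bar u-u_0)(x')|\le K\sum_n\eta_n\min\Big\{1,\frac{|x-x'|}{p_n}\Big\}\le K\eta_0\frac{|x-x'|^\alpha}{p_0^\alpha},$$
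where we used (\ref{scales}) and $0<\alpha<1$. Hence $\bar u\in\C^{1,\alpha}(\bar\omega,\R^{d+k})$. \qed

\section{Rigidity below codimension $d$ and a proof of Theorem \ref{th_rigid}}\label{sec_rigid}

We may assume that $k=d-1$. On the space of matrices $p\in\R^{k\times d}$, identified with $\R^D$ for $D=kd$, consider the constant $2$-forms:
$$\Omega_{ij}(p,p')=\langle pe_i,p'e_j\rangle-\langle p'e_i,pe_j\rangle,\qquad i,j=1\ldots d.$$
They encode the Gauss equations. We recall the argument of \cite{Moore}.

\begin{lemma}\label{lem_moore}
If all $\Omega_{ij}$ vanish on a subspace $V\subset\R^{k\times d}$, then $\dim V\le k$.
\end{lemma}

\begin{proof}
Choose $X\in\R^d$ for which the map $V\ni p\mapsto pX\in\R^k$ has maximal rank. We show that this map is injective. Let $pX=0$ and $Y\in\R^d$. Then $pY=p'X$ for some $p'\in V$, since otherwise $X+tY$ would give a larger rank for small $t\neq0$. Hence $|pY|^2=\langle p'X,pY\rangle=\langle pX,p'Y\rangle=0$, and so $p=0$.
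\end{proof}

The next lemma is a quantitative version of this fact. The forms are assumed small only in a weak sense, and the rate obtained is polynomial. We write $J(G)=\partial_1G\wedge\ldots\wedge\partial_dG$.

\begin{lemma}\label{lem_heat}
There are $\kappa\in(0,\frac12]$ and $C$, depending only on $d$, with the following property. Let $G:\bar B_1\subset\R^d\to\R^D$ be smooth with $|\nabla G|\le1$. Assume that:
$$G^*\Omega_{ij}=\mathrm d\theta_{ij}+E_{ij},\qquad|\theta_{ij}|+|E_{ij}|\le\sigma\le1.$$
Then $|\int\chi J(G)\,\mathrm dx|\le C\sigma^\kappa$ for all $\chi\in\C^1_c(B_1)$ with $|\chi|+|\nabla\chi|\le1$.
\end{lemma}

\begin{proof}
{\bf 1. (Algebra)} For a $d$-vector $a\in\Lambda^d\R^D$, let $\mathcal La$ be the collection of its contractions with the forms $\Omega_{ij}$. For $a\ne0$ define the symmetric matrix $M=M(a)$ by $\langle M\xi,\xi\rangle=|\xi\lrcorner a|^2/|a|^2$. Then $0\le M\le\Id$ and $\tr M=d$, so $\tr M^2\le d$. Equality forces $M$ to have rank $d$, which means that $a$ is simple. By Lemma \ref{lem_moore}, no nonzero simple $d$-vector has $\mathcal La=0$. By compactness there is $c_1\in(0,1)$ with $\tr M^2\le d-c_1+C|\mathcal La|/|a|$.

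Put $\mathcal P(a)=|a|^2(\Id-M)^2$ and $\mathcal P(0)=0$. This is a $\C^1$ function with $\mathcal P\ge0$ and $|\nabla\mathcal P(a)|\le C|a|$. For $|a|\le1$ and $\xi\in\R^D$ it satisfies:
\begin{equation}\label{alg}
\tr\mathcal P(a)\le(D-d-c_1)|a|^2+C|\mathcal La|,\qquad|a|^2|\xi|^2\le\langle\mathcal P(a)\xi,\xi\rangle+2|\xi\lrcorner a|^2.
\end{equation}

\step{2. (Heat flow)} Let $K_t$ be the kernel of $\partial_t=\Delta$ on $\R^D$. For $p\in\R^D$ and $0<t\le2$ define:
$$\mu_t(p)=\int_{B_1}K_t(p-G(x))\,\mathrm dx,\qquad T_t(p)=\int_{B_1}\chi(x)K_t(p-G(x))J(G)(x)\,\mathrm dx.$$
Set $a=T/\mu$ and $q=\nabla\log\mu$. Then $|a|\le1$. The function $e^{|p|^2/4t}\mu_t$ is a positive mixture of exponentials, hence log-convex:
\begin{equation}\label{harnack}
\nabla^2\log\mu_t\ge-\Id/(2t).
\end{equation}
For a constant $(d-1)$-form $\psi$, the field $\dv T=\sum_ie_i\lrcorner\partial_iT$ satisfies, by Stokes' theorem, $\langle\dv T,\psi\rangle=\int K_t(p-G)\,\mathrm d\chi\wedge G^*\psi$. So $|\dv T|\le C\mu$, and since $\dv T=\mu(q\lrcorner a+\dv a)$:
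\begin{equation}\label{closed}
|q\lrcorner a|\le C(1+|\nabla a|).
\end{equation}
For a constant $(d-2)$-form $\psi$ we have $\langle T,\Omega_{ij}\wedge\psi\rangle=\int\chi K_t(p-G)(\mathrm d\theta_{ij}+E_{ij})\wedge G^*\psi$. Integrating by parts in $\theta_{ij}$, we get $|\mathcal LT_t|\le C\sigma t^{-1/2}\mu_{2t}$ for $t\le1$.

Let $\eta\in(0,\frac12)$ be small, depending on $d$, and write $m=\mu^{1-\eta}$. Cover $B_1$ by $Ct^{-d/2}$ cubes of side $t^{1/2}$. Each contributes to $\mu_t$ at most a translate of $Ct^{d/2}K_{2t}$. By subadditivity of the power $1-\eta$ we obtain the first bound in:
\begin{equation}\label{mass}
\int m\le Ct^{\eta(D-d)/2},\qquad\frac1t\int m|\mathcal La|\le\frac Ct\int|\mathcal LT_t|^{1-\eta}\le Ct^{\eta(D-d)/2}.
\end{equation}
The second bound holds for $t_0\le t\le1$, where $t_0=\sigma^{1/3}$. It uses $|\mathcal La|\le C$ and the first bound at time $2t$.

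\step{3. (Monotonicity)} Define:
$$\Psi(t)=\int m|a|^2,\qquad X=\int m|a|^2|q|^2,\qquad Z=\int m|\nabla a|^2.$$
The function $m$ has Gaussian decay, while $a$, $q$ and their derivatives grow at most polynomially. This justifies the integrations by parts below. We have $\partial_tm=\Delta m+\eta(1-\eta)m|q|^2$, $\partial_ta=\Delta a+2q\cdot\nabla a$ and $\nabla m=(1-\eta)mq$. Consequently:
$$\Psi'=\eta(1-\eta)X+2\eta\int m\,q\cdot\nabla|a|^2-2Z\le\eta X+4\eta\sqrt{XZ}-2Z.$$
By (\ref{harnack}) and $\mathcal P\ge0$:
$$(1-\eta)\int m\langle\mathcal P(a)q,q\rangle=-\int m\dv(\mathcal P(a)q)\le\frac1{2t}\int m\tr\mathcal P(a)+C\sqrt{XZ}.$$
Combining this with (\ref{alg}), (\ref{closed}) and (\ref{mass}), we get for $t_0\le t\le1$:
$$(1-\eta)X\le\frac{D-d-c_1}{2t}\Psi+C\sqrt{XZ}+CZ+Ct^{\eta(D-d)/2}.$$
In both inequalities we use $\sqrt{XZ}\le\eta^{1/2}X+\eta^{-1/2}Z$, and then we eliminate $X$:
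$$\Psi'\le\eta\big(1+O(\eta^{1/2})\big)\frac{D-d-c_1}{2t}\Psi+(C\eta^{1/2}-2)Z+Ct^{\eta(D-d)/2}.$$
Fix $\eta$ small, and put $\nu=\eta c_1/4$ and $\gamma=\eta(D-d)/2-\nu$. Then $\Psi'\le\gamma\Psi/t+Ct^{\gamma+\nu}$, so that $(t^{-\gamma}\Psi)'\le C$ on $[t_0,1]$. By (\ref{mass}), $t_0^{-\gamma}\Psi(t_0)\le Ct_0^\nu$. At the time $t=t_0^\nu$ we therefore have $\Psi(t)\le Ct^{\gamma+1}$. Since $\mu_t\le Ct^{-D/2}$, the Cauchy-Schwarz inequality gives:
$$\Big|\int\chi J(G)\Big|^2=\Big|\int T_t\Big|^2\le\Psi(t)\int\mu_t^{1+\eta}\le Ct^{1-\nu-\eta d/2}\le Ct^{1/2}.$$
The lemma follows with $\kappa=\nu/12$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th_rigid}.} We take $\alpha_1=1-\frac{\kappa}{2d}$, and we may assume that the ball is $\bar B_1\subset\omega$.

\step{1. (A map of degree one)} Let $\mathcal J(x)=(\nabla u(x),\,u(x)-\nabla u(x)x)$. If $\mathcal J(x)=\mathcal J(x')$, then $|u(x)-u(x')|=|x-x'|$. As $u$ is $1$-Lipschitz on $\bar B_1$, it is then affine on $[x,x']$. Suppose, for a contradiction, that this never happens for $x,x'\in\bar B_1$ with $|x-x'|\ge1$.

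By compactness there are $c,c'>0$ such that $|\mathcal J(x)-\mathcal J(x')|\le c'$ implies $|x-x'|\le1-2c$. Take a smooth partition of unity $\{\phi_a\}$ near $\mathcal J(\bar B_1)$, subordinate to balls of radius $c'$ about points $\mathcal J(x_a)$. The smooth map $H=\sum_a\phi_ax_a$ satisfies $|H(\mathcal J(x))-x|\le1-2c$ on $\bar B_1$.

Let $u_\epsilon$ be the mollification of $u$ at scale $\epsilon$, and put $G=\nabla u_\epsilon$ and $\mathcal J_\epsilon=(G,u_\epsilon-Gx)$. For small $\epsilon$ we have $|H\circ\mathcal J_\epsilon-x|\le1-c$, so $H\circ\mathcal J_\epsilon$ has degree one over $B_c$. Fix $\phi\in\C_c^\infty(B_{c/2})$ with integral $1$. Since $\partial_i\mathcal J_\epsilon=(\partial_iG,-(\partial_iG)x)$:
\begin{equation}\label{degree}
1=\int_{B_1}\phi(H\circ\mathcal J_\epsilon)\det\nabla(H\circ\mathcal J_\epsilon)=\int_{B_1}\langle\Xi,J(G)\rangle.
\end{equation}
Here $\Xi$ is a fixed smooth function of $(x,\mathcal J_\epsilon(x))$, and it vanishes for $|x|>1-c/2$. Put $\rho=\epsilon^{1/2}$ and $\Lambda=C\epsilon^{\alpha-1}$, with $C$ such that $|\nabla G|\le\Lambda$. As $\alpha>\frac12$, we have $|\Xi|+\rho|\nabla\Xi|\le C$.

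\step{2. (The Gauss equations)} By (\ref{comm}), $|\nabla(G^TG)|\le C\epsilon^{2\alpha-1}$. By the formula for the Christoffel symbols, the $1$-forms $\theta_{ij}=\langle\partial_iu_\epsilon,\mathrm d\partial_ju_\epsilon\rangle$ obey the same bound.

Fix $x_0\in B_1$ and rotate the target so that $\nabla u(x_0)$ is the inclusion of $\R^d$. Split $G$ into its first $d$ rows $G'$ and its last $k$ rows $G''$. On $B_\rho(x_0)$ we have $|G-\nabla u(x_0)|\le C\rho^\alpha$, and hence:
$$|\partial_iG'|\le|G^T\partial_iG|+C\rho^\alpha\Lambda\le C\rho^\alpha\Lambda,\qquad|(G'')^*\Omega_{ij}-\mathrm d\theta_{ij}|\le C|\nabla G'|^2\le C\rho\Lambda^2.$$
The rescaled map $\xi\mapsto G''(x_0+\rho\xi)/(\rho\Lambda)$ thus satisfies the assumptions of Lemma \ref{lem_heat} with:
$$\sigma\le C\big(\epsilon^{2\alpha-1}\rho^{-1}\Lambda^{-2}+\rho\big)\le C\rho.$$
The components of $J(G)$ that involve $G'$ are bounded pointwise by $C\rho^\alpha\Lambda^d$. So for every $\chi$ supported in $B_\rho(x_0)$ with $|\chi|+\rho|\nabla\chi|\le C$, we get $|\int\chi J(G)|\le C\rho^{d+\kappa}\Lambda^d$.

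We now split $\Xi$ in (\ref{degree}) by a partition of unity into $C\rho^{-d}$ such pieces. This gives $1\le C\rho^\kappa\Lambda^d=C\epsilon^{\kappa/2-d(1-\alpha)}$, which is false for small $\epsilon$, because $\alpha>\alpha_1$. \qed

\appendix

\section{A proof of Lemma \ref{lem_step}}

\step{1. (The profiles)} Let $\mathcal T$ be the set of centres of those components of $W^{e(i)}(t_i)$ that lie in $W^j(t_i)$ for all $i\le j\le e(i)$. This set is $l$-periodic. By (\ref{count}) it has between $l/(C\ell)$ and $l/\ell$ points per period.

Fix a dyadic $h\le c_0/(10d)$, and assume $L_0\ge20/h$. The set:
$$\mathcal K=\{\xi\in\R;\ t_0+\ell\xi\in W^j(t_i)\mbox{ for all }j>e(i)\}$$
is $h$-periodic and does not depend on $t_0\in\mathcal T$. By (\ref{count}) there is a smooth probability density $\theta\le C$ supported in $\mathcal K\cap[-\frac h{10},\frac h{10}]$. Put $\p=\theta*(h-|\cdot|)_+$. Then $\|\p\|_2\le C$, and $\p''=\theta(\cdot+h)-2\theta+\theta(\cdot-h)$ is supported in $\mathcal K$. We use the translates:
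$$\p_+=\p,\qquad\p_-=\p(\cdot+4h),\qquad\p_{c1}=\p(\cdot-4ch-h),\qquad\p_{c2}=\p(\cdot-4ch),$$
for $c=1\ldots d-k$, and denote their indices by $\iota$. They are supported in $[-c_0,c_0]$. Their supports are disjoint, except within each pair $\p_{c1},\p_{c2}$. We have:
$$\mu_1\doteq\int(\p')^2\in[h,3h],\qquad\mu_2\doteq\int\p_{c1}'\p_{c2}\in[h^2/4,h^2].$$
Indeed, $\mu_2$ is an average of the same integrals for two tents $(h-|\cdot|)_+$ whose centres are between $0.8h$ and $1.2h$ apart. Define:
$$\chi_0=\tfrac12\big((\p_+')^2+(\p_-')^2\big),\qquad\chi(t)=\sum_{t_0\in\mathcal T}\chi_0\Big(\frac{t-t_0}\ell\Big).$$
The function $\chi$ is $l$-periodic, with $|\chi|+\ell|\chi'|\le C$ and mean value $\bar\chi\in[1/C,C]$.

\step{2. (The amplitudes)} Let $B_0=2\kappa R(1,\ldots,1)$ and $F_0=C_1\kappa R^2$, with $C_1$ large. Put $\tilde B=(B+B_0)/\bar\chi$ and $\tilde F=(F+F_0)/\bar\chi$. Define:
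$$(a_{c1},a_{c2})=\Big(\frac{\mu_1}{\mu_2}R\tilde B_c\Big)^{1/2}\Big(\cos\frac{z_c}{\ell R},\,\sin\frac{z_c}{\ell R}\Big).$$
The centres of mass of $(\p_+')^2$ and $(\p_-')^2$ are $4h$ apart. So there are unique $\lambda_\pm(x)$ such that:
$$\sum_c\big(a_{c1}\p_{c1}'+a_{c2}\p_{c2}'\big)^2-\lambda_+(\p_+')^2-\lambda_-(\p_-')^2$$
has vanishing moments of orders $0$ and $1$ in $\xi$. This expression then equals $\partial_\xi^2\mathsf q(\xi,x)$, with $\mathsf q$ supported in $|\xi|\le c_0$. The $\lambda_\pm$ are linear combinations, with bounded coefficients, of products of two amplitudes of a pair. For $C_1$ large we may set $a_\pm=(\tilde F/2-\lambda_\pm)^{1/2}\ge\kappa^{1/2}R$. Since $|\nabla(z_c/(\ell R))|_\ell=1/R\le1/l$, the assumption (\ref{FB}) gives:
\begin{equation}\label{ampl}
|\nabla^ma_\iota|_\ell\le C\kappa^{1/2}Rl^{-m}\quad\mbox{for }\;m\le4.
\end{equation}
We now define:
$$f(x)=\ell\sum_{t_0\in\mathcal T}\sum_\iota a_\iota(x)\,\p_\iota\Big(\frac{\langle\zeta,y\rangle-t_0}\ell\Big).$$
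Assertions (i) and (ii) follow from (\ref{ampl}), the definition of $\mathcal T$, and $\supp\p_\iota''\subset\mathcal K$.

\step{3. (The errors at scale $\ell$)} In the slab belonging to $t_0$, with $\xi=(\langle\zeta,y\rangle-t_0)/\ell$:
$$\nabla f\otimes\nabla f=\Big(\sum_\iota a_\iota\p_\iota'\Big)^2\zeta\otimes\zeta+2\ell\,\zeta\odot H+\ell^2Y\otimes Y,$$
where $Y=\sum_\iota\p_\iota\nabla a_\iota$ and $H=(\sum_\iota a_\iota\p_\iota')Y$. By construction, $(\sum_\iota a_\iota\p_\iota')^2=\tilde F\chi_0+\partial_\xi^2\mathsf q$. Moreover:
$$\int H\,\mathrm d\xi=\mu_2\sum_c(a_{c1}\nabla a_{c2}-a_{c2}\nabla a_{c1})=\mu_1\tilde B/\ell.$$
Hence $H=\chi_0\tilde B/\ell+\partial_\xi\mathsf v$, with $\mathsf v$ supported in $|\xi|\le c_0$. By (\ref{ibp}):
$$\nabla f\otimes\nabla f\equiv\chi(\langle\zeta,y\rangle)\big(\tilde F\zeta\otimes\zeta+2\zeta\odot\tilde B\big)+E',$$
where $E'=\ell^2(\nabla_x^2\mathsf q-2\,\sym\nabla_x\mathsf v+Y\otimes Y)$ in each slab. The bracket is a bounded sum of products. In each product, one factor is a function of $\xi$ bounded in $\C^2$. The other is quadratic in the amplitudes and contains two derivatives in total. By (\ref{ampl}), $[E']_\ell\le C\kappa R^2/l^2$.

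\step{4. (The errors at scales between $\ell$ and $l$)} Set $S'=F_0\zeta\otimes\zeta+2\zeta\odot B_0$. It remains to treat:
$$(\chi/\bar\chi-1)\big((F+F_0)\zeta\otimes\zeta+2\zeta\odot(B+B_0)\big).$$
The function $\chi/\bar\chi-1$ is $l$-periodic and has mean zero. We decompose it into its dyadic frequency bands, grouping together all frequencies above $1/\ell$, and integrate each band twice. This gives:
$$\chi/\bar\chi-1=\sum_{\ell\le\sigma\le l}q_\sigma'',\qquad|q_\sigma^{(m)}|\le C\sigma^{2-m}\quad(m\le3).$$
For the last band we used $|\chi'|\le C/\ell$. By (\ref{ibp}), the contribution of $q_\sigma''$ is equivalent to:
$$E_\sigma=q_\sigma\nabla^2F-2q_\sigma'\,\sym\nabla B.$$
By (\ref{FB}), $|\nabla^mF|_\sigma\le\kappa\sigma^{2-m}$ for $2\le m\le4$. Since $B$ carries a $z$-index, we also have $|\nabla^mB|_\sigma\le C\kappa\sigma^{2-m}$ for $1\le m\le3$. Thus $[E_\sigma]_\sigma\le C\kappa$, which proves (iii). \qed

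\section{A proof of Lemma \ref{lem_normal}}\label{appB}

\step{1. (General position)} We use two kinds of {\em labels} $\gamma$. These are the steps $i$, with directions $\zeta_i$, and the triples $(i,n,p)$ for $n,p=1\ldots k$, with directions $\zeta_{(i,n,p)}=e_p$. Given offsets $t_\gamma$, let:
$$d_\gamma(y)=\dist(\langle\zeta_\gamma,y\rangle-t_\gamma,\Z).$$
For any $k+1$ labels, the image of the torus $\R^k/\Z^k$ in $\R^{k+1}/\Z^{k+1}$ under $y\mapsto(\langle\zeta_\gamma,y\rangle)_\gamma$ is a null set. So we can choose the offsets in such a way that no $k+1$ of the functions $d_\gamma$ have a common zero. By compactness there is $c_0\le1/(10k)$ such that, at every point, at most $k$ of them are $\le(2k+1)c_0$.

\step{2. (The patches)} For a set $\Gamma$ of $n$ labels, $1\le n\le k$, define:
\begin{align*}
O_\Gamma&=\{d_\gamma<2nc_0\mbox{ for }\gamma\in\Gamma,\quad d_\gamma>2nc_0\mbox{ for }\gamma\notin\Gamma\},\\
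K_\Gamma&=\{d_\gamma\le(2n-1)c_0\mbox{ for }\gamma\in\Gamma,\quad d_\gamma\ge(2n+1)c_0\mbox{ for }\gamma\notin\Gamma\}\subset O_\Gamma.
\end{align*}
Every $y$ with $d_i(y)\le c_0$ lies in some $K_\Gamma$ with $i\in\Gamma$. To see this, order the values $d_\gamma(y)$ increasingly. Take the largest $n\le k$ for which the $n$-th value is at most $(2n-1)c_0$, and let $\Gamma$ consist of the first $n$ labels. The next value exceeds $(2n+1)c_0$, by maximality if $n<k$ and by part 1 if $n=k$.

The components of the sets $O_\Gamma$ are convex polytopes. They are bounded, because all coordinate directions occur among the labels, and there are finitely many of them modulo $\Z^k$. Let $\mathcal U_i$ consist of the components of $l_iO_\Gamma$, for all $\Gamma\ni i$. We call $\Gamma=\Gamma(U)$ the {\em type} of the patch $U$, and $|\Gamma|$ its {\em rank}. Patches of $\mathcal U_i$ of equal rank are disjoint, and each patch meets at most $C$ others.

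Choose cutoffs $\bar\varphi_U,\chi_U\in\C_c^\infty(U,[0,1])$ by rescaling and translating finitely many fixed ones. We require that $\bar\varphi_U=1$ near $U\cap l_iK_{\Gamma(U)}$ and that $\chi_U=1$ near $\supp\bar\varphi_U$.

\step{3. (Cutoffs that vary only on walls)} If $i=e(i)$, put $\varphi_U=\bar\varphi_U$. Otherwise, let $\gamma=(i,n,p)$. By (\ref{count}) there is a smooth, nonnegative, $l_{i+1}$-periodic function of mean one, supported in $W^j(t_\gamma)$ for all $i<j\le e(i)$, whose primitive $Y_\gamma$ satisfies:
$$|Y_\gamma(t)-t|\le l_{i+1},\qquad|Y_\gamma^{(m)}|\le Cl_{e(i)}^{1-m}\quad(m=1,2,3).$$
For $U\in\mathcal U_i$ of rank $n$, define:
$$\varphi_U(y)=\bar\varphi_U\big(Y_{(i,n,1)}(y_1),\ldots,Y_{(i,n,k)}(y_k)\big).$$
For large $L_0$, assertion (i) holds and $\varphi_U=1$ on $U\cap l_iK_{\Gamma(U)}$. Also, a patch $U'\in\mathcal U_j$ with $j>i$ meets the support of at most one $\varphi_U$, $U\in\mathcal U_i$, of each rank.

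Let $i<j\le e(i)$. If $\Gamma(U')$ contains no label $(i,n,p)$ with the given $n$, then all $Y_{(i,n,p)}(y_p)$ are constant on $U'$. So are then all $\varphi_U$ of rank $n$. Whatever the vectors $m_U$ are, it follows that:
\begin{equation}\label{span}
\dim\mathrm{span}\,\Phi_i(U')\le1+\#\{(n,p);\ (i,n,p)\in\Gamma(U')\}.
\end{equation}

\step{4. (The vectors)} We choose the vectors by induction on the step $j$ and, within a step, by decreasing rank. Let $U\in\mathcal U_j$ have rank $n$, and fix a point $y_U\in U$. Let $V$ be spanned by the following vectors, for all steps $i<j$ that belong to $\Gamma(U)$: by $\Phi_i(U)$ if $j\le e(i)$, and by $\Phi_i(y_U)$ if $j>e(i)$. The label $j\in\Gamma(U)$ contributes nothing, so (\ref{span}) gives $\dim V\le n-1$. Thus:
$$\dim V^\perp\ge k-n+1.$$

Consider all families of patches of $\mathcal U_j$ that meet $U$ and have pairwise distinct ranks larger than $n$. There are at most $C$ such families. The vectors of each span a space $Z$ of dimension at most $k-n$, so there is a unit vector $e_Z\in V^\perp$ orthogonal to $Z$. Comparing measures on the unit sphere of $V^\perp$, we find a unit vector $m_U\in V^\perp$ with $|\langle m_U,e_Z\rangle|\ge1/C$ for all these $Z$. In particular, $\dist(m_U,Z)\ge1/C$.

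The patches containing a given point have distinct ranks. By the last bound, the Gram determinant of their vectors is at least $1/C$. At each point of $\W_j^j$ one of the $\varphi_U$ equals $1$, by part 2. This proves (ii). Finally, if $U$ meets $\W_i^j$, then $i\in\Gamma(U)$, and (iii) follows from $m_U\in V^\perp$. \qed

\end{document}
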